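\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\tilde{\mathbf{A}}}
\newcommand{\tC}{\tilde{\mathbf{C}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
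\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\gotha}{\mathfrak{a}}
\newcommand{\gothI}{\mathfrak{I}}
\newcommand{\gotho}{\mathfrak{o}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tw}{Tw}

\title{Moduli of $p$-adic local systems and relative $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kedlaya and Liu embedded the $\Qp$-local systems on a rigid analytic space $X$ into a category of relative $(\varphi,\Gamma)$-modules. For $X$ proper, the cohomology groups of such a local system are now known to be Banach--Colmez spaces. We prove the nonabelian form of this finiteness theorem. Let $X$ be any proper rigid space, not necessarily smooth or algebraic, over a complete algebraically closed extension of $\Qp$. Then the $\Qp$-local systems of rank $n$ on $X$ form an Artin v-stack which is locally of finite dimension, and so do the relative $(\varphi,\Gamma)$-modules. To prove this, we construct a $p$-adic counterpart of the twistor space of Deligne and Hitchin: vector bundles over the period sheaves of $X$ form an Artin stack locally of finite type over $\Spa(\bA_{\inf}) \setminus V([p^\flat])$. Moreover, every family of such bundles over a Banach algebra is pulled back from a noetherian base.
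\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The relative $p$-adic Hodge theory of Kedlaya and Liu \cite{KL1, KL2} describes $\Qp$-local systems on a rigid analytic space in terms of modules over period rings. These rings are very large, and much of \cite{KL2} is devoted to showing that the resulting objects nonetheless behave like those of finite-dimensional geometry. That work and its successors concern one object at a time: its subobjects, its pullbacks, its cohomology. The purpose of this paper is to show that, on a proper space, the collection of \emph{all} such objects is itself a finite-dimensional geometric object.

In this introduction, we describe our two main theorems, outline the proofs, and then discuss related work. Throughout, $X$ is a proper rigid analytic space over a complete algebraically closed extension $C$ of $\Qp$, and $F$ is the tilt of $C$.

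\subsection{Local systems in families}

Local systems on a compact complex space have a finite-dimensional moduli stack because the fundamental group is finitely presented. There is no such reason in rigid geometry. Already the projective line carries nontrivial $\Qp$-local systems without lattices, coming from the Gross--Hopkins period map \cite{dJ}. Every family of morphisms $X \to \mathbb{P}^1$ thus yields a family of local systems on $X$. The natural parameter spaces for such families are perfectoid spaces $S$ over $F$.

Let $\Loc_n(X)$ be the stack whose $S$-points are the $\Qp$-local systems of rank $n$ on $X^\diamond \times_F S$. Let $\calM_n(X)$ be the stack whose $S$-points are the relative $(\varphi,\Gamma)$-modules of rank $n$ on $X^\diamond \times_F S$, that is, the vector bundles on its relative Fargues--Fontaine curve. When $X$ is a point, $\calM_n(X)$ is the stack $\Bun_n$, which Fargues and Scholze \cite{FS} proved to be an Artin v-stack.

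Our first main result is that \emph{$\calM_n(X)$ and $\Loc_n(X)$ are Artin v-stacks for every proper $X$} (Theorem~\ref{T:main} and Corollary~\ref{C:loc}). More precisely, after one prescribes the fibers at finitely many points of $X$, these stacks become, locally, spatial diamonds of finite dimension.

\subsection{The twistor space}

In complex geometry, the moduli spaces of Higgs bundles and of flat connections are fibers of a single family over $\mathbb{P}^1$, the twistor space of Deligne and Hitchin, and harmonic bundles give sections of this family \cite{Sim}. In our setting, the base is
\[
\calY = \Spa(W(\gotho_F)) \setminus V([p^\flat]),
\]
whose part in characteristic $0$ uniformizes the Fargues--Fontaine curve. For a Banach algebra $R$ over $\calY$, let $\Tw_n(R)$ be the groupoid of vector bundles of rank $n$ over the period sheaf of $X$ with coefficients extended to $R$ (Definition~\ref{D:Tw}).

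Our second main result is that \emph{$\Tw_n$ is an Artin stack, locally of finite type over $\calY$} (Theorem~\ref{T:twistor}). This holds in a strong sense: every object over an \emph{arbitrary} Banach algebra is pulled back from one of the charts. The fiber at the point of $\calY$ defined by $C$ is the moduli stack of v-vector bundles on $X$. That stack therefore deforms canonically to a rigid analytic stack over every other untilt of $F$, and over $F$ itself, although $X$ admits no comparable deformation (compare \cite[\S 8.8]{KL2}). The sections of $\Tw_n$ over the Fargues--Fontaine curve are the relative $(\varphi,\Gamma)$-modules on $X$.

\subsection{Outline of the proofs}

The charts are produced by the method of Kuranishi and Douady \cite{Kur, Dou}, applied to descent data on a perfectoid cover of $X$. The method needs the \v{C}ech complex of a bundle to be contractible modulo compact operators. To pass from a large coefficient ring $R$ to one of finite type, we must also approximate the contracting homotopies, and a general bounded $R$-linear operator admits no such approximation. We therefore prove contractibility within a smaller class of \emph{uniform} operators, which do (\S\ref{sec:fredholm}). The Kuranishi construction is then carried out starting from an approximate cocycle over a smooth base (\S\ref{sec:twistor}).

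In \S\ref{sec:moduli}, we pass to sections over the Fargues--Fontaine curve. Here we use two arguments of function theory. A form of Montel's theorem provides quasicompact neighborhoods. A form of Jensen's inequality, combined with Frobenius, shows that a section in such a neighborhood is determined by its values at a fixed finite set of untilts.

\subsection{Related work}

Finiteness of cohomology is due to Scholze \cite{Sch13} for $\mathbb{F}_p$-local systems. The case of $\Qp$-local systems was taken up in \cite{KL3}, and established in terms of Banach--Colmez spaces by Ansch\"utz--Le Bras--Mann \cite{ALM} and Li--Nizio\l--Reinecke--Zavyalov \cite{LNRZ}. We do not use these theorems, but \S\ref{sec:fredholm} follows the pattern of Cartan--Serre and Kiehl \cite{Kie} as adapted in \cite{Sch13, KL3}. Its local input is the estimate behind decompletion in toric towers \cite[\S 7.1]{KL2}, and singular spaces are treated by resolution as in \cite{LNRZ}.

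Heuer \cite{Heu} introduced the moduli of v-vector bundles as a small v-stack; for its relation to Higgs bundles, see \cite{HX, Bha}. The twistor interpretation of relative $(\varphi,\Gamma)$-modules is developed by Howe \cite{How} and by Ansch\"utz--Le Bras--Rodr\'iguez Camargo--Scholze \cite{ALRS}. The ``twistor stack'' of \cite{ALRS} is a space on which the bundles live, whereas ours is a space which parametrizes them. The closest representability theorem is that of Mikami \cite{Mik} for arithmetic families of $(\varphi,\Gamma)$-modules over a $p$-adic field. It proceeds through convergent versal deformations and an Artin criterion, on test algebras of finite type.

Our results are local on the moduli stacks. We do not determine their dimensions, singularities, or connected components.

\section{Period rings with coefficients}

We start with some linear algebra over perfect period rings, and then define the objects to be classified.

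\setcounter{theorem}{0}
\begin{hypothesis}
Normalize $|p| = p^{-1}$ on $C$ and $|a| = |a^\sharp|$ on $F$. Since only the diamond $X^\diamond$ will matter, assume that $X$ is reduced. Perfectoid rings carry their spectral norms, and fiber products of perfectoid spaces are taken in diamonds.
\end{hypothesis}

\subsection{Bases and splittings}

\begin{defn}
Let $A$ be a perfectoid $F$-algebra. For $r>0$ and a sum $x = \sum_{i \gg -\infty} p^i [a_i]$ with bounded coefficients $a_i \in A$, put
\[
\|x\|_r = \sup_i\, p^{-i/r} |a_i|.
\]
This is a power-multiplicative norm, which is multiplicative if $A$ is a field. Let $\tA^r(A)$ be the completion of the ring of such sums over $i \geq 0$. For a compact interval $I \subset (0,\infty)$ with rational endpoints, let $\tC^I(A)$ be the completion of the ring of all such sums for $\|x\|_I = \max_{r \in I} \|x\|_r$.

Fix a rational number $r_0 > 0$ and put
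\[
\bA = \tA^{r_0}, \qquad B = \bA(F), \qquad \rho = p^{-1/r_0}.
\]
Fix also $\kappa > 1$ with $\kappa^3 \rho < 1$. Norms on Banach $B$-modules and $B$-algebras are required to satisfy $\|bx\| \leq \|b\| \|x\|$; thus $\|[a]x\| = |a| \|x\|$ for $a \in F$. A \emph{$B$-affinoid algebra} is a quotient of a Tate algebra over $B$.
\end{defn}

\begin{remark} \label{R:standard}
We use the following standard facts.
\begin{enumerate}
\item[(a)] In $\bA(A)$ we have $\|[a]+[b]-[a+b]\| \leq \rho \max\{|a|,|b|\}$, by homogeneity of Witt vector addition.
\item[(b)] The ring $B$ is strongly noetherian \cite[Theorem~3.2]{Ked}. As $r_0$ grows, its adic spectrum exhausts $\calY$.
\item[(c)] The functor $\bA$ takes the rational localization defined by $f_i, g$ to the one defined by $[f_i],[g]$. It preserves finite \'etale maps, completed tensor products, and completed direct limits. For rational $r \leq r_0$ and for $I \subset (0,r_0]$, the rings $\tA^r(F)$ and $\tC^I(F)$ are rational localizations of $B$, whose base extensions to $\bA(A)$ are $\tA^r(A)$ and $\tC^I(A)$. See \cite[\S\S 5.3, 5.5]{KL1}, \cite[\S\S 4.1, 4.2]{KL2}, and \cite[\S II.1]{FS}.
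\end{enumerate}
\end{remark}

For the rest of this subsection, all perfectoid $F$-algebras are of countable type as Banach spaces. Such a space has a topological basis $(e_j)$ with $|e_j| \leq 1$ and $\max |c_j| \leq \kappa |\sum c_j e_j|$, and its closed subspaces are images of projectors of norm arbitrarily close to $1$ \cite[\S 2.7]{BGR}.

\begin{lemma} \label{L:basis}
For $(e_j)$ such a basis of $A$, the elements $[e_j]$ form a topological basis of $\bA(A)$ over $B$, and $\max \|b_j\| \leq \kappa \|\sum b_j [e_j]\|$.
\end{lemma}
\begin{proof}
Write $b_j = \sum_i p^i [b_{ji}]$. By Remark~\ref{R:standard}(a), the difference between $\sum_j b_j [e_j]$ and $\sum_i p^i [\sum_j b_{ji} e_j]$ has norm at most $\rho \max \|b_j\|$. The second of these elements has norm at least $\kappa^{-1} \max \|b_j\|$, whence the inequality. The same comparison approximates any $x \in \bA(A)$ by some $\sum b_j [e_j]$ to within $\kappa \rho \|x\|$, and we may iterate.
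\end{proof}

\begin{lemma} \label{L:split}
Let $0 \to A^0 \to A^1 \to \cdots$ be an exact complex whose terms are finite products of perfectoid $F$-algebras and whose differentials are matrices of $\ZZ$-linear combinations of continuous $F$-algebra homomorphisms. Then $\bA(A^\bullet)$ is contractible as a complex of Banach $B$-modules.
\end{lemma}
\begin{proof}
By the open mapping theorem, in each degree there is a constant $c$ such that every cocycle $a$ has a primitive of norm at most $c|a|$. The differential commutes with Frobenius, so we may replace $c$ by $c^{1/p^k}$ for any $k$. Hence $A^\bullet$ has an $F$-linear contraction $h$ of norm at most $\kappa$.

Choose bases as in Lemma~\ref{L:basis} and define a $B$-linear map $\tilde{h}$ by $\tilde{h}[e_j] = [h e_j]$. Then $\|\tilde{h}\| \leq \kappa^2$, and Remark~\ref{R:standard}(a) gives
\[
\|\tilde{h}[a] - [ha]\| \leq \kappa^3 \rho |a|, \qquad \|d[a] - [da]\| \leq \rho |a|.
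\]
It follows that $\|d\tilde{h} + \tilde{h}d - 1\| \leq \kappa^3 \rho < 1$. Thus $d\tilde{h} + \tilde{h}d$ is a null-homotopic automorphism.
\end{proof}

\begin{lemma} \label{L:points}
Suppose that the norm on $A$ is the supremum over the points $A \to F$. Then for any Banach $B$-algebra $R$, an element of $R \hot_B \bA(A)$ which maps to zero in $R$ at every such point is zero.
\end{lemma}
\begin{proof}
Let $x = \sum x_j [e_j]$ be nonzero. Choose $i$ with $\|x_i\|$ maximal, and $m \geq i$ with $\kappa^2 \|x_j\| < \|x_i\|$ for all $j>m$. In the dual of the span of $e_1,\dots,e_m$, the $\gotho_F$-module generated by evaluations at points contains the open unit ball. Hence the $i$-th coordinate functional on this span has the form $\sum_k c_k \mathrm{ev}_k$ with $|c_k| \leq \kappa^2$. The functional $\sum_k [c_k] \mathrm{ev}_k$ on $\bA(A)$ has norm at most $\kappa^2$, and for $j \leq m$ it sends $[e_j]$ to within $\kappa^2 \rho$ of $\delta_{ij}$. Its value on $x$ is therefore nonzero.
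\end{proof}

\subsection{Vector bundles and descent}

\begin{defn} \label{D:Tw}
For a separated rigid space $V$ over $C$, let $\calS_V$ be the category of affinoid perfectoid spaces $U$ over $V$ for which $\calO^\flat(U)$ is of countable type over $F$. For a Banach $B$-algebra $R$, put
\[
\bA(U) = \bA(\calO^\flat(U)), \qquad \bA_R(U) = R \hot_B \bA(U).
\]
An \emph{$R$-bundle} $E$ on $V$ assigns to each $U \in \calS_V$ a finite projective $\bA_R(U)$-module $E(U)$, together with transitive base extension isomorphisms. Let $\Tw_n(R)$ be the groupoid of $R$-bundles of rank $n$ on $X$. By Remark~\ref{R:standard}(c), it does not depend on the choice of $r_0$.
\end{defn}

\begin{defn} \label{D:cover}
An object of $\calS_V$ is \emph{small} if it is a finite disjoint union of spaces each mapping into an affinoid subspace of $V$. A fiber product over $V$ of two small objects is again a small object: each of its pieces is Zariski closed in a product over $C$, hence affinoid perfectoid \cite[\S II.2]{Sch15}.

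For $t \in |F^\times|$ with $\max\{\rho, p^{-1}\} < t < 1$, let $\DD_t$ be the polydisc $\{|T_i - 1| \leq t\}$ in a torus of dimension $d$. Extracting all $p$-power roots of the $T_i$ gives an affinoid perfectoid torsor $\tilde{\DD}_t \to \DD_t$ under $\Gamma = \Zp^d$.

Cover $X$ by finitely many affinoids and embed each as a closed subspace of such a polydisc. Let $\tilde{X}$ be the disjoint union of the pullbacks of these torsors; it is a small object of $\calS_X$. Let $\tilde{X}_k$ be its $(k+1)$-fold fiber product over $X$, with projections $p_0,\dots,p_k$. Functions of finite level are dense in $\calO(\tilde{X})$, so by the maximum principle, $\calO^\flat(\tilde{X})$ satisfies the hypothesis of Lemma~\ref{L:points}.
\end{defn}

\begin{prop} \label{P:descent}
The category of $R$-bundles on $X$ is equivalent to the category of pairs $(M,g)$, where $M$ is a finite projective $\bA_R(\tilde{X})$-module and $g: p_1^* M \to p_0^* M$ is an isomorphism over $\tilde{X}_1$ with $g_{01} g_{12} = g_{02}$. Moreover, on $B$-affinoid algebras, $\Tw_n$ satisfies \'etale descent.
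\end{prop}
\begin{proof}
Any $U \in \calS_X$ maps to $\tilde{X}$ after a rational covering followed by countable towers of finite \'etale covers. For the first assertion, it thus suffices to descend finite projective $\bA_R$-modules along coverings of these two kinds.

Rational coverings reduce to simple Laurent coverings \cite[Proposition~2.4.20]{KL1}. For these, the four rings form a Laurent covering by Remark~\ref{R:standard}(c), and their \v{C}ech complex is strict exact by Lemma~\ref{L:split}. They therefore form a glueing square, along which finite projective modules descend \cite[Proposition~2.7.5]{KL1}.

Now let $U'$ be the limit of a tower $\cdots \to U_1 \to U_0 = U$. By taking $p$-power roots, we find $a \in \calO^\flat(U_{k+1})$ of trace $1$ and of norm arbitrarily close to $1$. Then $\|\Tr[a] - 1\| < 1$, and $x \mapsto \Tr([a]x)/\Tr[a]$ is a retraction $\bA(U_{k+1}) \to \bA(U_k)$ of norm at most $|a|$. Composing such maps gives a bounded $A$-linear retraction $\tau$ of $A' = \bA_R(U')$ onto $A = \bA_R(U)$.

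A descent datum on $M'$ gives two maps $M' \rightrightarrows A' \hot_A M'$. Their equalizer $M$ is split by $\tau \otimes 1$, hence preserved by $A' \hot_A \bullet$; as usual, this gives $A' \hot_A M \cong M'$. By density, there is a map $A^N \to M$ whose base extension is surjective. If $s$ is a section of the base extension, then $\tau \circ s|_M$ is a section of $A^N \to M$. Thus $M$ is finite projective.

The last assertion reduces to simple Laurent coverings and finite \'etale covers of $\Spa(R)$ \cite[Proposition~8.2.20]{KL1}. The former give glueing squares by Lemma~\ref{L:basis}, and the latter are handled by faithfully flat descent.
\end{proof}

\section{A uniform Fredholm property}
\label{sec:fredholm}

We next show that the \v{C}ech complex of a bundle on $X$ is contractible modulo compact operators, in a form which survives approximation of the coefficients.

\setcounter{theorem}{0}
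\begin{hypothesis}
Throughout \S\ref{sec:fredholm}, let $R$ be a Banach $B$-algebra and let $E$ be an $R$-bundle on $X$.
\end{hypothesis}

\subsection{Uniform operators}

\begin{defn} \label{D:uniform}
Let $H,H'$ be Banach $B$-modules with finite or countable topological bases, and let $L(H,H')$ be the Banach module of bounded $B$-linear maps. A \emph{uniform operator} from $H$ to $H'$ is an element of
\[
R \hot_B L(H,H').
\]
Let $\calT_R$ be the idempotent completion of the resulting additive category. A uniform operator induces a map $R \hot_B H \to R \hot_B H'$ of no greater norm, compatibly with extension of $R$.

A morphism of $\calT_R$ is \emph{compact} if it is a limit of morphisms factoring through finite free modules. The compact morphisms form a closed two-sided ideal. Let $\overline{\calT}_R$ be the quotient category; its groups of morphisms are complete. A map of complexes in $\calT_R$ is \emph{negligible} if it is null-homotopic in $\overline{\calT}_R$.
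\end{defn}

\begin{remark} \label{R:objects}
Multiplication defines a homomorphism $\bA_R(U) \to R \hot_B L(\bA(U),\bA(U))$. Hence a finite projective $\bA_R(U)$-module, presented by an idempotent matrix, defines an object of $\calT_R$. A semilinear map over $U' \to U$ is a pullback followed by a matrix, so it defines a morphism of $\calT_R$. This construction is functorial, and we use it to view the modules $E(U)$ and their \v{C}ech complexes in $\calT_R$. It is unaffected by restriction of scalars along a finite \'etale map.
\end{remark}

\begin{remark} \label{R:formal}
The following hold in any additive category.
\begin{enumerate}
\item[(a)] If the augmented rows of a first quadrant double complex are contractible, then the augmentation into the total complex is a homotopy equivalence.
\item[(b)] Consider $m$ composable filtered maps between complexes having termwise split filtrations with $m$ graded pieces. If each map is null-homotopic on the graded pieces, then the composition is null-homotopic. Indeed, each map is homotopic to one which shifts the filtration by one step.
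\end{enumerate}
\end{remark}

\subsection{Resolutions}

It will be convenient to change coverings freely, for which we introduce the following language.

\begin{defn}
Let $V$ be a separated rigid space over $X$. Consider chain complexes $K$ in nonnegative degrees whose terms are formal finite direct sums of small objects of $\calS_V$, and whose differentials are matrices of $\ZZ$-linear combinations of morphisms. Such a complex, together with an augmentation to $V$, is a \emph{resolution} of $V$ if
\[
0 \to \calO^\flat(U) \to \calO^\flat(K_0 \times_V U) \to \calO^\flat(K_1 \times_V U) \to \cdots
\]
is exact for every small $U \in \calS_V$. Maps of resolutions are required to respect the augmentations. We write $K \times_V L$ for the total complex of the termwise product, and $E(K)$ for the cochain complex in $\calT_R$ obtained by evaluating $E$.
\end{defn}

\begin{example}
The sheaf $\calO^\flat$ is acyclic on affinoid perfectoid spaces for the v-topology \cite[\S 3.5]{KL2}. Hence any complex as above which resolves the free abelian v-sheaf $\ZZ[V]$ is a resolution; for example, so is the \v{C}ech complex of a small v-cover. If $\tilde{V} \to V$ is a small torsor under $\Gamma = \Zp^d$ with generators $\gamma_i$, then the Koszul complex of the $\gamma_i - 1$ on $\tilde{V}$ is also a resolution, since it computes continuous group cohomology.
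\end{example}

\begin{lemma} \label{L:compare}
The following statements hold.
\begin{enumerate}
\item[(a)] For any two resolutions $K,L$ of $V$, the complexes $E(K), E(L)$ are homotopy equivalent in $\calT_R$, and any map of resolutions $K \to L$ induces such an equivalence.
\item[(b)] Let $V' \subseteq V'' \subseteq V$ be open subspaces. Let $K,L$ be resolutions of $V$, let $K',L'$ be resolutions of $V',V''$ respectively, and let $f: K' \to K$ and $g: L' \to L$ be maps of resolutions. If $E(L) \to E(L')$ is negligible, then so is $E(K) \to E(K')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L$ be a resolution of $V$ and let $U \in \calS_V$ be small. The augmented complex $E(U) \to E(U \times_V L)$ is a direct summand of finitely many copies of the corresponding complex for $\bA$, so it is contractible by Lemma~\ref{L:split}. By Remark~\ref{R:formal}(a), the map $E(K) \to E(K \times_V L)$ is then a homotopy equivalence for every complex $K$ over $V$. This proves the first part of (a).

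Given $f: K \to L$, the map $f \times 1: K \times_V L \to L \times_V L$ commutes with the second projections, so it induces an equivalence. Comparing first projections shows that $f$ does too. For (b), apply the same reasoning to $f \times g: K' \times_V L' \to K \times_V L$. The second projections show that it induces a negligible map, and the first projections then show that $f$ does.
\end{proof}

\subsection{Toric towers over polydiscs}

We now make the local calculation. For $l \geq 0$, write $\Kos_l$ for the Koszul complex of the operators $\gamma_i^{p^l} - 1$.

\begin{lemma} \label{L:toric}
Take $t > t'$ as in Definition~\ref{D:cover}. Let $M$ be a finite projective $\bA_R(\tilde{\DD}_t)$-module with a continuous semilinear $\Gamma$-action, and let $M'$ be its base extension to $\tilde{\DD}_{t'}$. Then $\res: \Kos_0(M) \to \Kos_0(M')$ is negligible.
\end{lemma}
\begin{proof}
We first treat $\Kos_l$ for $l$ large. Put $\tau_i = [T_i^\flat]$ and choose $\lambda \in F$ of norm $t$. Since $t > \max\{\rho,p^{-1}\}$, Remark~\ref{R:standard} shows that $\bA(\tilde{\DD}_t)$ is the localization $\{|\tau_i - 1| \leq |[\lambda]|\}$ of $B\langle \tau_i^{\pm p^{-\infty}} \rangle$. That is,
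\begin{equation} \label{eq:decomp}
\bA(\tilde{\DD}_t) = \widehat{\bigoplus_{a}}\, D_t \tau^a, \qquad
D_t = B\left\langle \frac{\tau_1-1}{[\lambda]}, \dots, \frac{\tau_d-1}{[\lambda]} \right\rangle,
\end{equation}
where $a$ runs over $(\ZZ[p^{-1}] \cap [0,1))^d$. We use the supremum of the Gauss norms. The group $\Gamma$ acts isometrically by $\gamma_i \tau^a = [\epsilon^{a_i}] \tau^a$, where $\epsilon \in F$ is a compatible system of primitive $p$-power roots of unity.

For $l$ large, each $\gamma_i^{p^l} - 1$ has norm at most $1/2$ on $D_t$ and on $D_{t'}$. For all but finitely many $a$, some $i$ satisfies $|\epsilon^{p^l a_i} - 1| > \max\{\rho, 1/2\}$. For such $a$ and $i$, the operator $\gamma_i^{p^l} - 1$ is invertible on $D_t \tau^a$ and on $D_{t'} \tau^a$, with inverse of norm at most $2$. On the complex $\Kos_l$ of \eqref{eq:decomp}, with differential $d_0$, we thus obtain a $B$-linear map $h_0$ with
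\[
\|h_0\| \leq 2, \qquad d_0 h_0 + h_0 d_0 = 1 - \Pi,
\]
where $\Pi$ projects onto the finitely many remaining summands. The same formulas define operators for $t'$, and these commute with $\res$. Since $D_t \to D_{t'}$ is compact, so is $\res \circ \Pi$.

Present $M$ by an idempotent matrix $e$. Then $\gamma \in \Gamma$ acts on $M$ by $x \mapsto g_\gamma \gamma(x)$, where the matrix $g_\gamma = e g_\gamma \gamma(e)$ tends to $e$ as $\gamma$ tends to the identity. Consequently, for $d$ the differential of $\Kos_l(M)$, the uniform operators $d - e d_0$ and $d - d_0 e$ tend to zero as $l \to \infty$. The bound on $h_0$ does not depend on $l$. So if we put $h = e h_0 e$, then for $l$ large,
\[
\Theta := dh + hd = 1 - e \Pi e - \eta \qquad \text{with } \|\eta\| < 1.
\]
Define $h$ and $\Theta$ for $M'$ by the same formulas. In $\overline{\calT}_R$ we have $(1-\Theta) \res = \res \eta$, and hence $(1-\Theta)^k \res = \res \eta^k$. The series $\Sigma = \sum_{k \geq 0} (1-\Theta)^k \res$ therefore converges to a map of complexes in $\overline{\calT}_R$. Thus $\res = \Theta \Sigma$ is null-homotopic there.

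To pass to $\Kos_0$, form the Koszul complex of all $2d$ operators $\gamma_i - 1$ and $\gamma_i^{p^l} - 1$. Since the latter are multiples of the former, it has $\Kos_0$ as a functorial direct summand. It also has a filtration with $d+1$ graded pieces, each a sum of shifts of $\Kos_l$. Subdivide the passage from $t$ to $t'$ into $d+1$ steps, take $l$ large enough for all of them, and apply Remark~\ref{R:formal}(b).
\end{proof}

\subsection{Proper spaces}

\begin{defn}
For affinoid subspaces $V' \subseteq V$ of $X$, write $V' \Subset V$ if for each $g \in \calO^\circ(V)$ there is a monic polynomial $q$ over $\gotho_C$ such that $q(g)$ is topologically nilpotent on $V'$. This is the usual relative compactness \cite[\S 2.5]{Ber}; since $X$ is separated, it is preserved by finite intersections. If $X$ is smooth, then by properness it has two finite affinoid coverings $V'_i \Subset V_i$ in which each $V_i$ is \'etale over an affine space (see for instance \cite[Lemma~5.3]{Sch13}).
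\end{defn}

The following is a variant of \cite[Proposition~6.6.1]{Ach}.

\begin{lemma} \label{L:abhyankar}
Suppose that $V' \Subset V$ and that $V$ has \'etale coordinates $x_1,\dots,x_d$. Then there is a finite \'etale map $V \to \DD_t$ taking $V'$ into $\DD_{t'}$ for some $t' < t$.
\end{lemma}
\begin{proof}
We may use the unit polydisc in place of $\DD_t$. Choose a finite map $(g_1,\dots,g_d)$ to it. After applying monic polynomials, we may assume that the $g_i$ are topologically nilpotent on $V'$. Choose $c \in C^\times$ with all $|c x_i| < 1$, and put $f_i = g_i^{p^N} + c x_i$. The map $f$ is finite because its reduction is \cite[\S 6.3.5]{BGR}. Its Jacobian matrix with respect to $x$ tends to the scalar matrix $c$ as $N \to \infty$, so $f$ is \'etale for $N$ large.
\end{proof}

\begin{theorem} \label{T:fredholm}
The \v{C}ech complex $E(\tilde{X}_\bullet)$ is contractible in $\overline{\calT}_R$.
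\end{theorem}
\begin{proof}
By Lemma~\ref{L:compare}(a), we may use any resolution of $X$.

Suppose first that $X$ is smooth, and choose coverings $V'_i \Subset V_i$ as above, for $1 \leq i \leq m$. Pulling back concentric polydiscs along the maps of Lemma~\ref{L:abhyankar}, we obtain chains
\[
V_i = V_i^{(0)} \Supset V_i^{(1)} \Supset \cdots \Supset V_i^{(m)} \supseteq V'_i
\]
with compatible affinoid perfectoid covers $\tilde{V}_i^{(k)}$. For a nonempty set $J$ of indices, the fiber product over $X$ of the $\tilde{V}_j^{(k)}$ for $j \in J$ covers $V_J^{(k)} = \bigcap_{j \in J} V_j^{(k)}$. Its \v{C}ech complex $K_J^{(k)}$ resolves $V_J^{(k)}$. The alternating total complex $K^{(k)}$ of the $K_J^{(k)}$ resolves $X$, and is filtered by $\#J$ with $m$ graded pieces.

We have $V_J^{(k+1)} \Subset V_J^{(k)}$. Apply Lemma~\ref{L:abhyankar} to this pair and pull back the toric tower. The sections of $E$ on this pullback form a finite projective module over $\bA_R(\tilde{\DD}_t)$. Its $\Gamma$-action is continuous, because $\bA_R(U \times \Gamma)$ is the ring of continuous functions $\Gamma \to \bA_R(U)$. By Lemmas~\ref{L:toric} and~\ref{L:compare}(b), the map $E(K_J^{(k)}) \to E(K_J^{(k+1)})$ is negligible. By Remark~\ref{R:formal}(b), so is $E(K^{(0)}) \to E(K^{(m)})$. The last map is also a homotopy equivalence, which proves the claim.

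In general, we induct on $\dim X$. By \cite[Theorem~5.2.2]{Tem}, there is a proper surjection $X' \to X$ with $X'$ smooth, which is an isomorphism outside a nowhere dense closed subspace $Y$ having nowhere dense preimage $Y'$. The sequence of v-sheaves
\[
0 \to \ZZ[Y'] \to \ZZ[X'] \oplus \ZZ[Y] \to \ZZ[X] \to 0
\]
is exact, because $X' \to X$ is a v-cover and $X' \times_X X'$ is covered by $X'$ and $Y' \times_Y Y'$. Choose compatible v-covers of the four spaces, each small over its own base and over $X$; to obtain compatibility, take fiber products over $X$. The cone of the map from the \v{C}ech complex for $Y'$ to the sum of those for $X'$ and $Y$ is then a resolution of $X$. All three constituents give contractible complexes in $\overline{\calT}_R$, and hence so does the cone.
\end{proof}

\section{The twistor space}
\label{sec:twistor}

We now construct charts of finite type for $\Tw_n$ and represent its diagonal.

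\subsection{Noetherian approximation}

\begin{defn} \label{D:limit}
A directed system of Banach $B$-algebras $R_\sigma$ with contractive transition maps \emph{converges} to $R$ if there are compatible contractive maps $R_\sigma \to R$ whose images have dense union, and the norm in $R$ of any element of the direct limit is the infimum of its norms in the $R_\sigma$.

Tensor product seminorms commute with direct limits and are unaffected by completion. The same two properties therefore hold for the system $R_\sigma \hot_B H$, for any Banach $B$-module $H$. In particular, uniform operators over $R$ can be approximated over the $R_\sigma$. Moreover, any finite set of strict upper bounds which the approximations satisfy over $R$ holds over $R_\sigma$ for $\sigma$ large.
\end{defn}

\begin{defn}
Let $\sigma$ be a finite set of polynomials over $B$ which contains every variable occurring in it. Put
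\[
P_\sigma = B\langle T_f : f \in \sigma \rangle / (T_f - f : f \in \sigma),
\]
where each variable $x$ is identified with $T_x$, and give $P_\sigma$ the quotient norm. We call this a \emph{Weierstrass algebra} with \emph{generators} $T_f$. A homomorphism out of $P_\sigma$ is a choice of values of the variables making every $f \in \sigma$ power-bounded.

Such a homomorphism lifts along any surjection of Banach algebras with square-zero kernel. Indeed, if $x$ is power-bounded modulo the kernel, write $x^k = b_k + a_k$ with the $b_k$ bounded and the $a_k$ in the kernel. Then $a_{k+1} - x a_k$ is bounded, so $a_k$ is bounded.
\end{defn}

\begin{lemma} \label{L:approx}
Every Banach $B$-algebra $R$ is the limit of a convergent system of Weierstrass algebras whose generators map to elements of norm less than $1$.
\end{lemma}
\begin{proof}
Take one variable for each element of $R$ of norm less than $1$. The resulting polynomial ring surjects onto $R$. Let $\sigma$ run over the finite sets as above consisting of polynomials of norm less than $1$ in $R$. If a polynomial $f$ has norm less than $|c|$ in $R$, with $c \in F$, then $f/[c] \in \sigma$ for $\sigma$ large. Then $f$ has norm at most $|c|$ in $P_\sigma$, which proves convergence.
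\end{proof}

\subsection{Charts}

\begin{defn} \label{D:chart}
Let $P$ be a Weierstrass algebra, and let $M$ be a projective $\bA_P(\tilde{X})$-module of rank $n$ presented by an idempotent matrix. Put $C^k = \Hom(p_k^* M, p_0^* M)$ over $\bA_P(\tilde{X}_k)$, with the matrix norm. For $g \in C^1$, put
\[
d^0 u = g u_1 - u_0 g, \qquad d^1 \alpha = g_{01} \alpha_{12} - \alpha_{02} + \alpha_{01} g_{12}.
\]
We do not assume that $g$ is a cocycle. The failure of $g+\alpha$ to be one is measured by
\[
\calF(\alpha) = (g+\alpha)_{01} (g+\alpha)_{12} - (g+\alpha)_{02} = \calF(0) + d^1 \alpha + \alpha_{01} \alpha_{12}.
\]

A \emph{chart} consists of such $P,M,g$, constants $\varepsilon > 0$ and $\theta < 1$, a quotient $Z$ of a Tate algebra $P\langle y_1,\dots,y_m \rangle$, and an object $E_Z \in \Tw_n(Z)$ with underlying module $M_Z$, such that the following conditions hold.
\begin{enumerate}
\item[(a)] Let $R' \to R''$ be a surjection of Banach $B$-algebras with square-zero kernel. Given a homomorphism $z: Z \to R''$, an object $E' \in \Tw_n(R')$, and an isomorphism $z^* E_Z \cong E'_{R''}$, both $z$ and the isomorphism lift to $R'$.
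\item[(b)] Let $P \to R'$ be contractive, and let $\alpha \in C^1_{R'}$ satisfy $\calF(\alpha) = 0$ and $\|\alpha\| < \varepsilon$. Then $P \to R'$ extends to a homomorphism $z: Z \to R'$ with $\|z(y_i)\| \leq \theta$, and there is an isomorphism $z^* E_Z \cong (M_{R'}, g+\alpha)$ of the form $1+u$ with $\|u\| < 1$.
\end{enumerate}
A \emph{presentation} of $E \in \Tw_n(R')$ in the chart is an isomorphism $(M_{R'}, g+\alpha) \cong E$, with $\alpha$ as in (b), for a map $P \to R'$ sending the generators to elements of norm less than $1$.
\end{defn}

\begin{theorem} \label{T:chart}
For any Banach $B$-algebra $R$, every $E \in \Tw_n(R)$ has a presentation in some chart.
\end{theorem}
\begin{proof}
\emph{Step 1: approximation.} Write $R$ as a limit of algebras $P$ as in Lemma~\ref{L:approx}; we will enlarge $P$ as needed. Approximate an idempotent presenting $E(\tilde{X})$ by a matrix $e$ over $\bA_P(\tilde{X})$ with $e^2 - e$ very small. The iteration $e \mapsto 3e^2 - 2e^3$ converges to a nearby idempotent, whose image $M$ satisfies $M_R \cong E(\tilde{X})$ (see \cite[\S 5.6]{KL2}). The idempotent defining the locus where $M$ does not have rank $n$ vanishes over $R$, so it vanishes for $P$ large.

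Let $g_R \in C^1_R$ be the descent datum of $E$. With $g = g_R$, the sequence $C^0_R \to C^1_R \to C^2_R$ is isomorphic in $\calT_R$ to the beginning of the \v{C}ech complex of $E^\vee \otimes E$. Apply Theorem~\ref{T:fredholm}, and approximate the compact errors by morphisms of finite rank. We obtain uniform operators
\[
h^k: C^k \to C^{k-1} \quad (k=1,2), \qquad \nu^k: C^k \to B^{m_k}, \quad \iota^k: B^{m_k} \to C^k \quad (k=0,1)
\]
over $R$ such that
\begin{equation} \label{eq:theta}
\Theta_0 = h^1 d^0 + \iota^0 \nu^0, \qquad \Theta_1 = d^0 h^1 + h^2 d^1 + \iota^1 \nu^1
\end{equation}
both differ from the identity by operators of norm less than $1$. Let $c > 1$ exceed the norms of $g_R$ and of all $h^k, \nu^k, \iota^k$. Choose $\lambda \in F^\times$ and then $\varepsilon > 0$ such that, for $\delta = |\lambda|$,
\[
c^3 \delta < 1, \qquad \theta := c^3 \varepsilon/\delta < 1.
\]

By Definition~\ref{D:limit}, for $P$ large we can find $g, h^k, \nu^k, \iota^k$ over $P$ with the following properties. Their norms are less than $c$; the operators \eqref{eq:theta} satisfy $\|\Theta_k - 1\| < 1$; and
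\[
\|\calF(0)\| < \delta, \qquad \|\Delta^* g - 1\| < 1, \qquad \|g_R - g\|_R < \varepsilon,
\]
where $\Delta: \tilde{X} \to \tilde{X}_1$ is the diagonal. In particular, $\Theta_0$ and $\Theta_1$ are isometric automorphisms. The last inequality will give the presentation of $E$, so it remains to complete these data to a chart.

\emph{Step 2: construction of $Z$.} Let $Q$ be the Tate algebra over $P$ in $m_1 + m_0$ variables $y_i$, and write $(v,w) = [\lambda] y \in Q^{m_1} \oplus Q^{m_0}$. For $\alpha \in C^1_Q$, put
\begin{align*}
G(\alpha) &= d^0(h^1 \alpha - \iota^0 w) + h^2 \calF(\alpha) + \iota^1(\nu^1 \alpha - v) \\
&= G(0) + \Theta_1 \alpha + h^2(\alpha_{01} \alpha_{12}).
\end{align*}
We have $\|G(0)\| \leq c^2 \delta$ and $c^3 \delta < 1$. By the contraction mapping theorem, $G$ has a unique zero $\alpha_Q$ of norm at most $c^2 \delta$. Uniqueness also holds after any contractive base extension. Let $Z$ be the quotient of $Q$ defined by the equations
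\begin{equation} \label{eq:slice}
h^1 \alpha_Q = \iota^0 w, \qquad \calF(\alpha_Q) = 0, \qquad \nu^1 \alpha_Q = v,
\end{equation}
read coordinatewise using Lemma~\ref{L:basis}. The ideal they generate is closed because $Q$ is noetherian.

Over $Z$, the element $g + \alpha_Q$ satisfies the cocycle identity. Its restriction to the diagonal is then an idempotent at distance less than $1$ from the identity, so it equals the identity. The cocycle identity now shows that $g + \alpha_Q$ is invertible. By Proposition~\ref{P:descent}, it defines $E_Z \in \Tw_n(Z)$.

\emph{Step 3: condition (b).} For $u \in C^0_{R'}$ of norm less than $1$, define $u * \alpha$ by
\[
g + u * \alpha = (1+u_0)^{-1} (g+\alpha) (1+u_1).
\]
Then $u * \alpha = \alpha + d^0 u + q(u)$, where $q(0) = 0$ and $q$ has Lipschitz constant at most $c^2 \varepsilon$ on the ball $\|u\| \leq c\varepsilon$. The equation
\[
h^1(u * \alpha) + \iota^0 \nu^0 u = 0
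\]
is equivalent to $u = -\Theta_0^{-1} h^1(\alpha + q(u))$. Since $c^3 \varepsilon < 1$, it has a solution in this ball. Put $\alpha' = u * \alpha$, $v = \nu^1 \alpha'$, and $w = -\nu^0 u$. Then $\|\alpha'\| \leq c^2 \varepsilon$ and $\|v\|, \|w\| \leq c^3 \varepsilon$. These values define a map $Q \to R'$ under which $\|y_i\| \leq \theta$. By construction $\alpha'$ satisfies the three equations \eqref{eq:slice}, so $G(\alpha') = 0$. By uniqueness, $\alpha'$ is the image of $\alpha_Q$, and so $Q \to R'$ factors through $Z$.

\emph{Step 4: condition (a).} Let $\gotha$ be the kernel of $R' \to R''$; it is a Banach $Z$-module via $z$. Lift $Q \to R''$ to $Q \to R'$. By projectivity, the given isomorphism lifts to an isomorphism of modules $M_{R'} \cong E'(\tilde{X})$. The descent datum of $E'$ then becomes $g + \alpha'$ with $\alpha' \equiv \alpha_Q \pmod{\gotha}$.

For $u \in \gotha \hot_P C^0$ we have $u * \alpha' = \alpha' + d' u$, where $d'$ is defined like $d^0$ but using $g + \alpha_Q$. The operator $h^1 d' + \iota^0 \nu^0$ over $Z$ differs from $\Theta_0$ by at most $c^3 \delta$, so it is invertible. We may thus solve
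\[
(h^1 d' + \iota^0 \nu^0) u = \iota^0 w - h^1 \alpha'.
\]
Replace $\alpha'$ by $u * \alpha'$. Then change the lift $Q \to R'$, keeping it fixed on $P$, by replacing $w$ with $w - \nu^0 u$ and $v$ with $\nu^1 \alpha'$. Now $\alpha'$ satisfies \eqref{eq:slice}. Thus $\alpha'$ and the image of $\alpha_Q$ are zeros of $G$ which agree modulo $\gotha$. The derivative of $G$ at $\alpha_Q$ differs from $\Theta_1$ by at most $c^3 \delta$, so it is invertible and the two zeros coincide. Hence $Q \to R'$ factors through $Z$ and induces $E'$.
\end{proof}

\subsection{Morphisms}

For $x \in \tilde{X}(C)$ and an $R$-bundle $E$, write $E_x$ for the fiber at $x$; it is a finite projective $R$-module.

\begin{prop} \label{P:sections}
Let $R$ be a $B$-affinoid algebra and let $E$ be an $R$-bundle on $X$.
\begin{enumerate}
\item[(a)] There is a finite $R$-module $N$ such that $H^0(X, E_{R'}) = \Hom_R(N,R')$, functorially in the Banach $R$-algebra $R'$.
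\item[(b)] There are points $x_1,\dots,x_s \in \tilde{X}(C)$ such that evaluation at these points is induced by a surjection $\bigoplus_j E_{x_j}^\vee \to N$.
\end{enumerate}
\end{prop}
\begin{proof}
By Theorem~\ref{T:fredholm}, there is an invertible uniform operator on $E(\tilde{X})$ of the form $\Theta = hd + \iota \nu$, where $\iota \nu$ factors through $B^m$. If $du = 0$, then $u = \Theta^{-1} \iota \nu u$. Thus $\nu$ identifies $H^0(X,E_{R'})$ with the set of $v \in (R')^m$ satisfying
\[
d \Theta^{-1} \iota v = 0, \qquad \nu \Theta^{-1} \iota v = v.
\]
In coordinates, these are linear equations over $R$. Let $N$ be the quotient of $R^m$ by the corresponding linear forms. This proves (a), and shows that evaluation at $x$ is induced by a map $E_x^\vee \to N$.

Maximal ideals of $R$ are closed, so we may apply Lemma~\ref{L:points} to their residue fields. It shows that the images of the $E_x^\vee$ generate $N$ modulo every maximal ideal. Hence they generate $N$, and finitely many of them suffice.
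\end{proof}

\begin{cor} \label{C:rigid}
Let $R$ be a $B$-affinoid algebra and let $E_1, E_2 \in \Tw_n(R)$. There are points $x_1,\dots,x_s$ with the following property. Over any Banach $R$-algebra $R'$, a tuple $\beta$ of isomorphisms $\beta_j: E_{1,x_j} \to E_{2,x_j}$ extends to at most one isomorphism $E_1 \to E_2$. It extends if and only if a certain finitely generated ideal $\gothI(\beta)$ of $R'$, whose formation commutes with base extension, is zero.
\end{cor}
\begin{proof}
Apply Proposition~\ref{P:sections} to $E_1^\vee \otimes E_2$ and to $E_2^\vee \otimes E_1$. Let $\gothI(\beta)$ be generated by the values of $\beta$ and $\beta^{-1}$ on the kernels of the two surjections. If both tuples extend, then the extensions are mutually inverse, provided that the points are also chosen to work for $E_i^\vee \otimes E_i$.
\end{proof}

\subsection{Representability}

\begin{theorem} \label{T:twistor}
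The stack $\Tw_n$ is an Artin stack locally of finite type over $\calY$. That is, it is a stack for the \'etale topology on adic spaces locally of finite type over $\calY$, its diagonal is representable by such spaces, and it admits a smooth surjection from such a space. Moreover, every object of $\Tw_n$ over an arbitrary Banach $B$-algebra is pulled back from a $B$-affinoid algebra which is smooth over $\Tw_n$.
\end{theorem}
\begin{proof}
We may work over $B$ for each $r_0$. The stack property is Proposition~\ref{P:descent}. By Proposition~\ref{P:sections}(a), the pairs of mutually inverse morphisms between two objects over $R$ form a Zariski closed subspace of an affine space over $\Spa(R)$. This represents the diagonal.

For any chart, the map $\Spa(Z) \to \Tw_n$ is thus representable and locally of finite type. By condition (a) of Definition~\ref{D:chart}, it has the infinitesimal lifting property, so it is smooth \cite[Definition~1.6.5]{Hub}. The charts form a set up to isomorphism. By Theorem~\ref{T:chart} and condition (b), every object is pulled back from one of them.
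\end{proof}

\begin{remark}
If $R$ is a perfectoid $C$-algebra and $r_0 \geq 1$, then $\bA_R(U) = R \hot_C \calO(U)$, and $\Tw_n(R)$ is the groupoid of v-vector bundles on $X \times_C \Spa(R)$. Thus the v-stack studied in \cite{Heu} arises from a rigid analytic Artin stack, and every affinoid perfectoid family of v-vector bundles is pulled back from a rigid analytic family. Likewise, the fiber of $\Tw_n$ at $p=0$ is a rigid analytic Artin stack over $F$ classifying vector bundles over $\calO^\flat$.
\end{remark}

\section{Moduli of \texorpdfstring{$(\varphi,\Gamma)$}{(phi, Gamma)}-modules}
\label{sec:moduli}

We finally bring in Frobenius, and study the sections of $\Tw_n$ over the Fargues--Fontaine curve.

\setcounter{theorem}{0}
\begin{hypothesis}
Throughout \S\ref{sec:moduli}, all v-stacks and their products are taken over $\Spd(F)$. Put
\[
r_0 = p^2, \qquad I = [p^{-2}, p^2], \qquad I' = [p^{-1}, p], \qquad J' = [p^{-1}, 1].
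\]
\end{hypothesis}

\subsection{Framings}

\begin{defn}
Let $\calM = \calM_n(X)$ be the v-stack $S \mapsto \Bun_n(X^\diamond \times S)$. For $S = \Spa(A,A^+)$ affinoid perfectoid and $R = \tC^I(A)$, we have $\bA_R(U) = \tC^I(A \hot_F \calO^\flat(U))$. We may thus describe $\calM(S)$ by descent from $\tilde{X} \times S$, using the equivalence between vector bundles on the curve and $\varphi$-modules \cite[\S 4.6]{KL2}. Namely, it is the groupoid of pairs $(E,\Phi)$, where $E \in \Tw_n(\tC^I(A))$ and $\Phi: \varphi^* E \cong E$ is an isomorphism over $I \cap p^{-1} I$. The same holds with $I'$ and $J'$ in place of $I$ and $I \cap p^{-1} I$. An object is specified by countably many elements of $A$, so $\calM$ is a small v-stack.
\end{defn}

\begin{remark} \label{R:zero locus}
For $b \in \tC^I(A)$, the norm of the specialization of $b$ at a point of the Berkovich spectrum of $A$ is a continuous function of that point, with maximum $\|b\|_I$. This is clear for finite sums $\sum p^i [a_i]$, and follows in general by approximation. Hence the condition $b = 0$ defines a closed subspace of $\Spa(A,A^+)$. It is an intersection of rational subspaces, and so is affinoid perfectoid. The same applies to the other intervals.
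\end{remark}

\begin{hypothesis} \label{H:chart}
Until \S\ref{subsec:conclusion}, fix a chart. Let $Z^\varphi$ be the Frobenius twist of $Z \hot_B \tC^I(F)$. It is a $B$-affinoid algebra carrying the object $\varphi^* E_Z$, so the product ring $Z^+ = Z \times Z^\varphi$ carries an object of $\Tw_n$. Fix points $x_1,\dots,x_s$ as in Corollary~\ref{C:rigid} for the two pullbacks of this object to $Z^+ \hot_B Z^+$.
\end{hypothesis}

\begin{lemma} \label{L:spread}
Let $S = \Spa(A,A^+)$ be affinoid perfectoid and let $E \in \Tw_n(\tC^I(A))$. Let $L$ be a perfectoid field containing the completed residue field at a point $y \in S$, and suppose given a presentation of $E$ in the chart over $\tC^I(L)$. Then there are an open map $\Spa(A',A^{\prime+}) \to S$ of affinoid perfectoid spaces whose image contains $y$, and an $A$-algebra homomorphism $A' \to L$, such that the presentation lifts to one over $\tC^I(A')$. We may also arrange that any finitely many strict upper bounds satisfied by the lifted data over $L$ hold over $A'$.
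\end{lemma}
\begin{proof}
Let $A''$ be the perfectoid Tate algebra over $A$ with one variable for each element of $L$ of norm less than $1$. It surjects onto $L$, and $\tC^I(A'')$ surjects onto $\tC^I(L)$. Its adic spectrum is open over $S$: every rational subset comes from a finite-dimensional ball, and such balls are universally open \cite[Proposition~23.11, Theorem~24.1]{ECD}.

Let $A'$ run over the localizations of $A''$ defined by finitely many conditions $|a| \leq |c|$, with $a \in \ker(A'' \to L)$ and $c \in F^\times$. Each has a point over $y$. The intersection of their Berkovich spectra is a single point, so by compactness the rings $\tC^I(A')$ converge to $\tC^I(L)$ in the sense of Definition~\ref{D:limit}.

Lift the values of the variables of $P$. For $A'$ far enough along the system, the generators of $P$ have norm less than $1$, so we get a map $P \to \tC^I(A')$. Next lift the isomorphism $M \to E(\tilde{X})$ and its inverse to homomorphisms of modules. Further along, both compositions are at distance less than $1$ from the identity, so the lift is an isomorphism. Still further along, the resulting $\alpha$ has norm less than $\varepsilon$ and the other bounds hold.
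\end{proof}

\begin{cor} \label{C:open}
The points of $\calM$ which have a presentation in the chart over some perfectoid field form an open substack $\calU$. The diagonal of the evaluation map $\calU \to \Bun_n^s$ at $x_1,\dots,x_s$ is a closed immersion.
\end{cor}
\begin{proof}
Openness follows from Lemma~\ref{L:spread}. The lemma also shows that for any map $S \to \calU$, the bundle $E$ is pulled back from $Z$ locally for the v-topology on $S$. Given two such objects and a $\varphi$-equivariant tuple $\beta$, Corollary~\ref{C:rigid} and Remark~\ref{R:zero locus} show that $\beta$ extends uniquely and precisely on a closed subspace of $S$. By uniqueness over $I \cap p^{-1} I$, the extension commutes with $\Phi$.
\end{proof}

\subsection{Quasicompact neighborhoods}

\begin{hypothesis} \label{H:T}
Until \S\ref{subsec:conclusion}, fix a strictly totally disconnected space $T = \Spa(A,A^+)$ and a map $T \to \Bun_n^s$, given by bundles $\calE_1,\dots,\calE_s$. Present their sections over $\tC^I(A)$ by idempotent matrices. The pullbacks $\calU_T \subseteq \calM_T$ classify objects equipped with $\varphi$-equivariant \emph{framings} $\beta_j: E_{x_j} \cong \calE_j$.

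Fix $\eta, c \in p^{\mathbb{Q}}$ with $\theta < \eta < 1$. Let $O \subseteq \calU_T$ consist of the points having a presentation in which the generators of $P$ have norm less than $\eta$ and the matrices of the $\beta_j^{\pm 1}$ have norm less than $c$. By Lemma~\ref{L:spread}, $O$ is open. As $\eta$ and $c$ vary, these subspaces cover $\calU_T$.
\end{hypothesis}

\begin{prop} \label{P:montel}
There is a map $W \to \calM_T$, with $W$ affinoid perfectoid, whose image $N$ is a quasicompact v-sheaf containing $O$. Over $I'$, the bundle on $W$ is pulled back from $Z$ by a map under which the generators of $P$ and the $y_i$ have norm at most $\eta$.
\end{prop}
\begin{proof}
Consider the following finite list of \emph{coordinates}, each with a bound $b$: the generators of $P$ and the $y_i$, with bound $\eta$; and the matrix entries of the $\beta_j^{\pm 1}$, with bound $c$. For each coordinate, adjoin to $A$ variables $a_i$ for $i \in \ZZ$, together with their $p$-power roots, subject to
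\[
p^{-i/r} |a_i| \leq b \qquad (r \in I).
\]
Let $A_0$ be the resulting perfectoid Tate algebra. Let $W_0$ be its adic spectrum, taken with the smallest ring of integral elements containing $A^+$, so that $W_0 \to T$ is proper. Since $I'$ lies in the interior of $I$, each series $\sum_i p^i [a_i]$ converges in $\tC^{I'}(A_0)$ to an element of norm at most $b$. We call these elements the universal coordinates.

Using Remark~\ref{R:zero locus}, we now impose three closed conditions in turn. First, the universal coordinates satisfy the equations of $Z$, and so define a bundle $E$ over $I'$. Second, the matrices define mutually inverse isomorphisms $\beta_j^{\pm 1}$ between $E_{x_j}$ and $\calE_j$. Third, the isomorphisms $\varphi^* E_{x_j} \cong E_{x_j}$ over $J'$ obtained by transport from the $\calE_j$ extend to an isomorphism $\Phi: \varphi^* E \cong E$; this condition is closed by Hypothesis~\ref{H:chart}. The resulting space $W$ maps to $\calM_T$. As in Corollary~\ref{C:open}, $W \times_{\calM_T} W$ is a closed subspace of $W \times_T W$. Hence $N$ is a quasicompact v-sheaf.

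Let $S \to O$ be a map with $S$ affinoid perfectoid; we must show that $S \times_{\calM_T} W \to S$ is a v-cover. We may assume that the bundle on $S$ is pulled back from $Z$. Then $S \times_{\calM_T} W$ is closed in $S \times_T W$, hence proper over $S$. It thus suffices to lift points of rank $1$.

Given such a point, choose a presentation over a field $L$ as in the definition of $O$. By condition (b) of Definition~\ref{D:chart}, the framed object is described by coordinates in $\tC^I(L)$ obeying our bounds. Each of these is a limit of finite sums $\sum p^i [a_i]$ obeying the same bound. So for each $\delta > 0$, there are points in the Berkovich spectrum of $A_0 \hot_A L$ at which the universal coordinates are within $\delta$ of the given ones over $I'$. These points form nested closed sets, which by compactness have a common point. This point is the required lift.
\end{proof}

\subsection{Evaluation at untilts}

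It remains to see that $N$ is a spatial diamond. We will embed it into a finite product of framed fibers of the twistor space.

\begin{lemma} \label{L:quotient}
Let $K$ be a complete algebraically closed extension of $\Qp$. Let $V$ be a Zariski closed subspace of the product of an open polydisc and an affine space over $K$. Let $\calR \subseteq V \times_K V$ be a Zariski closed equivalence relation with smooth projections. Then $Q = V^\diamond/\calR^\diamond$ admits a surjective \'etale map from the diamond of a finite-dimensional rigid space. In particular, it is a separated, locally spatial diamond.
\end{lemma}
\begin{proof}
Let $z: \Spa(L,L^+) \to V$ be a geometric point. Its equivalence class $\calR_z$ is smooth and Zariski closed in $V_L$. Intersect it with a closed polydisc over $K$ containing $z$, and let $D$ be a connected component of the intersection, of dimension $e$.

Suppose that $e>0$, and rescale the polydisc to have radius $1$. The reduction of $D$ is finite over that of the polydisc, so some coordinate function has the Gauss point in its image on $D$. Being nonconstant, this function is flat. Its image is therefore open, and contains all but finitely many residue discs. As we are in characteristic $0$, it has finitely many critical values. So it has a nonempty smooth fiber over some element of $K$. Repeating this step, we find $e$ coordinate functions and $e$ values in $K$ cutting out a subspace $H \subseteq V$ which meets $\calR_z$ transversally at some $L$-point $z'$.

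Let $H^\circ \subseteq H$ be the Zariski open set of points $h$ at which these $e$ functions are \'etale coordinates on $\calR_h$. By the Jacobian criterion, $\calR \cap (V \times H^\circ) \to V$ is \'etale. The space $H^\circ$ is partially proper, so $z'$ extends to an $(L,L^+)$-point of it. Hence $z$ lies in the image of this \'etale map.

The disjoint union of all such $H^\circ$ thus surjects onto $Q$, and presents $Q$ as the quotient by an \'etale equivalence relation. Such a quotient is a diamond \cite[Proposition~11.8]{ECD}. It is separated since $\calR$ is closed. The images of affinoid open subspaces of the $H^\circ$ form a basis of quasicompact open subspaces, so it is locally spatial.
\end{proof}

\begin{defn}
Choose distinct elements $\zeta_1, \zeta_2, \ldots$ of $\overline{\mathbb{F}}_p^\times \subset F$, and put $\xi_k = p - [\zeta_k p^\flat]$. These elements are pairwise comaximal in $\tC^{I'}(F)$, and the quotient by $\xi_k$ is an untilt $C_k$ of $F$.

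Let $V_k$ be the rigid space over $C_k$ classifying a point of $Z$ at which the generators of $P$ and the $y_i$ are topologically nilpotent, together with a basis of each fiber $E_{Z,x_j}$. Isomorphism of bundles respecting the bases is an equivalence relation on $V_k$. It is Zariski closed by Corollary~\ref{C:rigid}, and it has smooth projections by condition (a) of Definition~\ref{D:chart}. Let $Q_k$ be the quotient, to which Lemma~\ref{L:quotient} applies.

Since $T$ is totally disconnected, we may choose a basis of each $\calE_j/\xi_k \calE_j$. Reduction modulo $\xi_k$ then defines a map $W \to V_k^\diamond$, which induces a map $N \to Q_k$.
\end{defn}

\begin{prop} \label{P:jensen}
For $m$ large, the map $N \to T \times Q_1 \times \cdots \times Q_m$ is injective.
\end{prop}
\begin{proof}
Let $A_2$ be the ring of functions on $W \times_T W$. Over $\tC^{I'}(A_2)$ we have two bundles $E_1,E_2$, and comparing their framings gives a tuple $\beta$. Let $f_1,\dots,f_a$ generate $\gothI(\beta)$. The two maps to $N$ agree on the locus where the $f_i$ vanish. The two maps to $Q_k$ agree on the locus where the $f_i$ vanish modulo $\xi_k$. Both loci are determined by their field-valued points. We must therefore find $m$ such that at any point $A_2 \to L$, the $f_i$ vanish as soon as they are all divisible by $\xi_1 \cdots \xi_m$.

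We claim that the $f_i$ and the $\varphi(f_i)$ generate the same ideal of $\tC^{J'}(A_2)$. The first ideal expresses the condition that $\beta$ extends, and the second that $\varphi^* \beta$ extends. These conditions are identified by $\Phi_1$ and $\Phi_2$. Over a $B$-affinoid algebra, where all ideals are closed, this forces the two ideals to coincide. The general case follows by base extension: by Proposition~\ref{P:sections}, the data involved (points of $Z^+$, the $\Phi_i$, and $\beta$) are specified by finitely many elements, and so are pulled back from such an algebra.

Now consider a point $A_2 \to L$ at which the $f_i$ are not all zero, and put
\[
\psi(r) = r \log \max_i \|f_i\|_r \qquad (r \in I').
\]
This is a finite convex function, as is $r \log \|x\|_r$ for any nonzero $x \in \tC^{I'}(L)$. We have $\|\varphi(x)\|_{r/p} = \|x\|_r^p$. By the claim, there is therefore a constant $c_1$, independent of the point, such that $|\psi(r) - \psi(pr)| \leq c_1$ for $r \in J'$. Consequently,
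\[
D(\psi) := \frac{\psi(p) - \psi(1)}{p-1} - \frac{\psi(1) - \psi(p^{-1})}{1-p^{-1}} \leq 3c_1.
\]
The functional $D$ is additive, and nonnegative on convex functions. On the function $r \log \|\xi_k\|_r = -\min\{1,r\} \log p$ it takes the value $\log p$. If all the $f_i$ are divisible by $\xi_1 \cdots \xi_m$, then multiplicativity of the norms gives $D(\psi) \geq m \log p$. Thus any $m > 3c_1/\log p$ has the required property.
\end{proof}

\subsection{The main theorem}
\label{subsec:conclusion}

Recall that a small v-stack is \emph{Artin} if its diagonal is representable in locally spatial diamonds and it admits a separated, cohomologically smooth surjection from a locally spatial diamond \cite[Definition~IV.1.1]{FS}.

\begin{theorem} \label{T:main}
For any proper rigid space $X$ over $C$, the stack $\calM_n(X)$ is an Artin v-stack. More precisely, it is covered by open substacks $\calU$ for each of which evaluation at finitely many points of $X$ defines a map $\calU \to \Bun_n^s$ that is separated, representable in locally spatial diamonds, and locally of finite transcendence dimension.
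\end{theorem}
\begin{proof}
By Theorem~\ref{T:chart} applied to the rings $\tC^I(L)$, the open substacks $\calU$ of Corollary~\ref{C:open} cover $\calM_n(X)$. Fix one of them, and take $T$ and $O$ as in Hypothesis~\ref{H:T}.

By Propositions~\ref{P:montel} and~\ref{P:jensen}, $O$ is open in a quasicompact subsheaf $N$ of $T \times Q_1 \times \cdots \times Q_m$. By Lemma~\ref{L:quotient}, this product is a quasiseparated, locally spatial diamond of finite transcendence dimension over $T$. A quasicompact subsheaf of such a diamond is a spatial diamond \cite[Proposition~11.20]{ECD}. Hence $\calU_T$ is a locally spatial diamond, locally of finite transcendence dimension over $T$.

The map $\calU \to \Bun_n^s$ is separated by Corollary~\ref{C:open}. For separated maps, representability in locally spatial diamonds may be checked on a v-cover of the target \cite[Proposition~13.4]{ECD}. This proves the second assertion. Finally, $\Bun_n^s$ is Artin, and so is any small v-stack which is representable in locally spatial diamonds over an Artin v-stack \cite[Theorem~IV.1.19, Proposition~IV.1.8]{FS}. The Artin property may be checked on an open covering, so the first assertion follows.
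\end{proof}

\begin{cor} \label{C:loc}
The stack $\Loc_n(X)$ of $\Qp$-local systems of rank $n$ on $X$ is open in $\calM_n(X)$. In particular, it is an Artin v-stack, and it has the local description given in Theorem~\ref{T:main}.
\end{cor}
\begin{proof}
The classifying stack of $\mathrm{GL}_n(\Qp)$ is the open substack of $\Bun_n$ consisting of the geometrically trivial bundles, by \cite{KL1} or \cite[Theorem~III.2.4]{FS}. Given a map $S \to \calM_n(X)$, the preimage of its complement is closed in $X^\diamond \times S$. Since $X$ is proper, the image of this preimage is closed in $S$. The complement of that image represents $S \times_{\calM_n(X)} \Loc_n(X)$.
\end{proof}

\end{document}
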